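\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage[linktocpage]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbk}{\Bbbk}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ad}{\operatorname{Ad}}
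\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On the algebraic modular functor conjecture in arbitrary Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe how the quantum cluster algebra $\cO_q(\sP_{G,\bbS})$ of a moduli space of $G$-local systems behaves when the surface is cut along a simple closed curve. The centralizer of the quantum traces along the curve is canonically isomorphic to the Weyl group invariants in a central quotient of the algebra of the cut surface. This proves the algebraic modular functor conjecture of Fock--Goncharov and Goncharov--Shen in types $B$ to $G$. Type $A$ was settled by Schrader and Shapiro.
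\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a split simple adjoint group with Lie algebra $\fg$, root lattice $Q$ and Weyl group $W$. Let $\bbS$ be an oriented surface with marked points, which are punctures or special points on the boundary. The moduli space $\sP_{G,\bbS}$ of framed $G$-local systems with pinnings is a cluster Poisson variety \cite{FG06a}, \cite{GS19}. Its quantization $\cO_q(\sP_{G,\bbS})$ consists of the elements that are Laurent polynomials in every quantum cluster chart.

These algebras are the natural setting for the positive representations of Frenkel--Ip \cite{FI14}. The Drinfeld double $\fD_q(\fg)$ of the quantum Borel subalgebra embeds into the algebra of a punctured disk with two special points, by work of Schrader--Shapiro \cite{SS19}, Ip \cite{Ip18} and Goncharov--Shen \cite{GS19}. Shen \cite{She22} determined the image in the simply laced case, and Ip--Ye \cite{IY23} showed that the Chevalley generators are polynomials in every chart. Gluing two disks along a boundary interval gives the coproduct.

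To decompose a tensor product, one has to cut the twice punctured disk along the closed curve that surrounds both punctures. Cutting along an interval is built into the cluster structure, but cutting along a closed curve is not. Fock--Goncharov \cite[Section 6.2]{FG09} and Goncharov--Shen \cite[Conjectures 2.27 and 2.29]{GS19} conjectured that it obeys the gluing law of a modular functor. We use the formulation in \cite[Conjecture 1.1]{SS25}.

Let $c$ be a simple closed curve on $\bbS$. Cut along $c$ and shrink the two new boundary circles to punctures $p_\pm$, obtaining a surface $\bbS'$. We call $c$ \emph{admissible} if each component of $\bbS'$ contains a marked point of $\bbS$, and no component is a twice punctured sphere or a once punctured disk with one special point. The first condition is part of the conjecture, and the second holds whenever $c$ is not peripheral. The monodromy around a puncture $p$ gives central monomials $\mu_p^\beta$ for $\beta\in Q$, and a copy $W_p$ of $W$ acts by changing the framing at $p$. Let $\beta^*=-w_0\beta$, and let $\cI_c$ be the ideal generated by the elements $\mu_{p_+}^\beta-\mu_{p_-}^{\beta^*}$. It is preserved by the subgroup $W(c)\subset W_{p_+}\times W_{p_-}$ of pairs $(w,w_0ww_0)$.

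\begin{mainthm}[Theorem \ref{MainThm}]
Let $G$ be of any type other than $A$, and let $c$ be admissible. There is a canonical commutative subalgebra $R_G(c)\subset\cO_q(\sP_{G,\bbS})$, and a canonical isomorphism from its centralizer
\[
\eta_c:\cO_q(\sP_{G,\bbS})^{R_G(c)}\xrightarrow{\ \sim\ }\big(\cO_q(\sP_{G,\bbS'})/\cI_c\big)^{W(c)}
\]
over $\bbk_q=\Z[q^{\pm1/d}]$. It is equivariant under the mapping classes that preserve $c$, and it identifies $R_G(c)$ with the representation ring $\bbk_q[Q]^W$ at $p_+$. The centralizer is also the algebra of invariants of the Dehn twist along $c$.
\end{mainthm}

For $G=PGL_{n+1}$ the conjecture was proved by Schrader--Shapiro \cite{SS25}, so it now holds for every simple adjoint group. Their proof builds on the analytic work of Kashaev \cite{Kas01} and Teschner \cite{Tes07} in rank one, and on their study of tensor products of positive representations \cite{SS17}. They find a chart in which the traces along $c$ are the Hamiltonians of the $q$-Toda chain, and then apply an algebraic Whittaker transform.

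Our proof uses neither such a chart nor Whittaker functions. We grade the quantum torus of an ordinary triangulation by the root lattice, so that the Dehn twist is a monomial map followed by a unipotent one. An invariant of the twist is then determined by its part of degree zero, and this part is its image under $\eta_c$. Invariance under a simple reflection only involves the degrees along one simple root, and so it follows from a computation with the Kronecker quiver. Surjectivity comes from a comparison of leading terms: a minimal exponent of a $W$-invariant element is a tropical point fixed by the twist, and the theta function of that point provides a lift.

Several ingredients have a history. Degenerating a triangulation to one that spirals around a curve is an idea of Fock--Goncharov \cite{FG16}. The Dehn twist on an annulus is the factorization map of \cite{HKKR00}, and its action on theta functions was used in rank one by Mandel--Qin \cite{MQ23}. We need quantum theta functions for skew-symmetrizable seeds and for central quotients. We therefore prove the required versions of results of Gross--Hacking--Keel--Kontsevich \cite{GHKK}, Davison--Mandel \cite{DM21} and Qin \cite{Qin24}.

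Section \ref{sec:prelim} contains this general cluster theory. In Section \ref{sec:moduli} we recall the seeds of $\sP_{G,\bbS}$ and describe them near a puncture and near a closed curve. In Section \ref{sec:cut} we construct $\eta_c$ and prove the Main Theorem. Section \ref{sec:app} gives applications to quantum traces and to the coproduct of the quantum group, and some open questions.

\section{Preliminaries on cluster algebras}
\label{sec:prelim}

\subsection{Basic definitions}

A \emph{seed} $\s$ is a basis $(\bfe_i)_{i\in I}$ of a lattice $N$ with a skew-symmetric form $\{\cdot,\cdot\}$ taking values in $\frac1d\Z$. It comes with a set $I_\uf\subset I$ of unfrozen indices and positive integers $d_k$ such that $d_k\{\bfe_k,N\}\subset\Z$ for $k\in I_\uf$. We write $m(\bfe_i)$ for the coordinates of $m\in N$, and we put
\[
N_\uf:=\sum_{i\in I_\uf}\Z\bfe_i,\qquad P:=\sum_{i\in I_\uf}\N\bfe_i.
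\]
The quantum torus $\bbk_q[N]$ has the relations $q^{\{n_1,n_2\}}z^{n_1}z^{n_2}=z^{n_1+n_2}$. The set of exponents of an element $f$ is denoted by $\supp f$.

For $k\in I_\uf$, put $[a]_+:=\max(a,0)$ and
\[
T_k(m):=m+d_k\{\bfe_k,m\}\bfe_k,\qquad \phi_k(m):=m+[d_k\{\bfe_k,m\}]_+\bfe_k.
\]
The mutated seed has the basis $\bfe_k'=-\bfe_k$ and $\bfe_j'=\phi_k(\bfe_j)$ for $j\ne k$. Let $q_k=q^{1/d_k}$ and $\Psi_q(x)=\prod_{r\ge1}(1+q^{2r-1}x)^{-1}$. The expressions $f$ and $f'$ of one element in the old and new charts are related by
\begin{equation}
\label{Transition}
f=\Ad_\Psi f',\qquad T_kf=\Ad_{\Psi'}^{-1}f',\qquad \Psi:=\Psi_{q_k}(z^{\bfe_k}),\quad\Psi':=\Psi_{q_k}(z^{-\bfe_k}).
\end{equation}
The two formulas are equivalent. Consider the part of $f$ on a line $n+\Z\bfe_k$, and let $D=d_k\{\bfe_k,n\}$. To obtain $f'$, one multiplies it by $D$ factors of the form $1+q^rz^{\bfe_k}$ if $D\ge0$, and divides it by $-D$ such factors if $D<0$.

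We call a Laurent polynomial $f$ \emph{regular at} $\bfe_k$ if $f'$ is a Laurent polynomial. The algebra $\cO_q(\cX)$ consists of the elements that are Laurent polynomials in every seed of the mutation class.

Consider a sequence of mutations starting at $\s$. Whenever the mutated vector lies in $-P$, apply $T_k^{-1}$ to the new chart. The unfrozen basis vectors are then the $c$-vectors, which lie in $\pm P$ by sign coherence \cite{GHKK}. By \eqref{Transition}, this normalization has the following property:
\begin{equation}
\label{Green}
\begin{gathered}
\text{each step is a conjugation by a power series in some $z^n$ with $n\in P$,}\\
\text{and its piecewise linear map $\phi$ adds non-negative multiples of $n$.}
\end{gathered}
\end{equation}
The sequence is \emph{reddening} if the final unfrozen vectors are the $-\bfe_i$, in some order.

\subsection{Theta functions}

The following construction is the one of \cite{KS14} and \cite{GHKK}, written without broken lines. For its quantum version see \cite{Man21} and \cite{DM21}.

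\begin{thm}
\label{Theta}
Each seed determines linear functionals $c_m$, $m\in N$, on series supported in finitely many translates of $P$. They are compatible with isomorphisms of seeds and have the following properties.
\begin{enumerate}
\item We have $c_m(z^n)\in\bbk_q$ and $c_m(z^m)=1$, and $c_m(z^n)=0$ unless $m\in n+P$. If $\{\kappa,N\}=0$, then $c_{m+\kappa}(z^\kappa f)=c_m(f)$.
\item If $f$ is regular at $\bfe_k$, then $c_m(f)=c'_{\phi_k(m)}(f')$, where $c'$ refers to the mutated seed.
\item Let $\vartheta_n$ be the series supported in $n+P$ with $c_m(\vartheta_n)=\delta_{mn}$. If there is a reddening sequence, then $\vartheta_n\in\cO_q(\cX)$, and its expression in the mutated seed is $\vartheta'_{\phi_k(n)}$.
\end{enumerate}
\end{thm}

\begin{proof}
We work over $\Q(q^{1/d})$ until the last step.

\emph{Definition.} Let $g$ be a series supported in $P$ with constant term $1$. For each $m\in N$ it factors uniquely as $g=g_+^mg_0^mg_-^m$, where the three factors have constant term $1$, and their other exponents $n$ have $\{m,n\}$ positive, zero and negative respectively. Let $a_m(g)$ be the coefficient of $z^m$ in $\log g_0^m$. This is the coefficient of $z^m$ in $g$ plus a polynomial in lower coefficients. So there is a unique $g=g_\s$ with
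\begin{equation}
\label{Initial}
\sum_ma_m(g)z^m=\sum_{i\in I_\uf}\log\Psi_{q_i}(z^{\bfe_i}).
\end{equation}
Define $c_m(f)$ to be the coefficient of $z^m$ in $(g_+^m)^{-1}fg_+^m$. Apart from integrality, (1) is clear.

\emph{Mutation.} Fix $k$, and let the \emph{level} of an exponent be the sum of its unfrozen coordinates other than the $k$-th. Let $\cR$ be the ring of series $F$ of level bounded below such that both $F$ and $\wt F:=\Ad_\Psi F$ have finitely many terms in each level. On a line $m+\Z\bfe_k$, we can prescribe $F$ freely if $\{m,\bfe_k\}\ge0$, and we can prescribe $\wt F$ freely if $\{m,\bfe_k\}<0$.

Hence we can construct, level by level, an element $h\in\cR$ with the following properties. It equals $1$ plus terms of positive level with exponents in $N_\uf$. For $m$ of positive level, the value prescribed in \eqref{Initial} is taken by $a_m(h)$ if $\{m,\bfe_k\}\ge0$, and by $a_m(\wt h)$ otherwise. We claim that
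\begin{equation}
\label{gMutation}
g_\s=\Psi h,\qquad g_{\mu_k(\s)}=h\Psi'.
\end{equation}
The factorizations of $\Psi h$ at $m$ and of $h\Psi'$ at $\phi_k(m)$ are as follows:
\[
\begin{array}{c|c|c}
\{m,\bfe_k\}&\Psi h&h\Psi'\\ \hline
>0&(\Psi h_+)\,h_0\,h_-&h_+\,h_0\,(h_-\Psi')\\
=0&(\Ad_\Psi h_+)(\Psi h_0)\,h_-&h_+\,(h_0\Psi')(\Ad_{\Psi'}^{-1}h_-)\\
<0&\wt h_+\,\wt h_0\,(\wt h_-\Psi)&(\Psi'\,T_k\wt h_+)(T_k\wt h_0)(T_k\wt h_-)
\end{array}
\]
If $\{m,n\}=0$, then $z^n$ commutes with $z^{m-n}$, so a commutator with $z^n$ has no term $z^m$. Thus the factors $\Psi,\Psi'$ in the middle row do not affect $a_m$ when $m$ has positive level. Since $\phi_k(r\bfe_j)=r\bfe_j'$ for $j\neq k$ and $r>0$, the series $\Psi h$ and $h\Psi'$ satisfy \eqref{Initial} for their respective seeds.

Choose a total group order on $N$ that compares levels first and has $\bfe_k>0$. Both $g_\s$ and $\Psi h$ have well-ordered support. If they were different, then $a_m$ would distinguish them at the least exponent $m$ where they differ. This proves the first equality in \eqref{gMutation}, and an order with $\bfe_k<0$ proves the second.

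Now let $f'\in\cR$ and $f=\Ad_\Psi f'$. By the table, $c_m(f)$ and $c'_{\phi_k(m)}(f')$ are both equal to the coefficient of $z^m$ in
\[
h_+^{-1}f'h_+\quad\text{if }\{m,\bfe_k\}\ge0,\qquad\qquad \wt h_+^{-1}f\,\wt h_+\quad\text{if }\{m,\bfe_k\}<0.
\]
This proves (2). These expressions also allow us to solve $c_m(f)=\delta_{mn}$ with $f'\in\cR$, level by level. Comparing least exponents as before, we get $f=\vartheta_n$ and $f'=\vartheta'_{\phi_k(n)}$. So these two series have finitely many terms on each line in the direction $\bfe_k$, and they are related by \eqref{Transition}.

\emph{Finiteness.} Follow $\vartheta_n$ along a reddening sequence. By \eqref{Green}, its support stays in $n+P$. In the last seed it is a theta function, so its support also lies in a translate of $-P$, and is therefore finite. Finiteness passes from a seed to all its neighbors, because only finitely many lines are involved. This proves (3).

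\emph{Integrality.} After adding frozen directions, we may assume that $\{n,N\}=\epsilon_n\Z$ with $\epsilon_n>0$ for each nonzero $n\in P$. Call $g$ integral if conjugation by $g$ preserves series with coefficients in $\bbk_q$. The dilogarithms $\Psi_{q^{\epsilon_n}}(q^rz^n)$ are integral, with linear terms $q^rz^n/(q^{\epsilon_n}-q^{-\epsilon_n})$. Any minimal nonconstant term of an integral series is an integer combination of such terms. So if $g$ is integral, its factors $g^m_\pm,g^m_0$ can be built order by order from these dilogarithms and their inverses.

By the remark on commutators, the series $\exp\sum a_n(g)z^n$, summed over the ray through $m$, is then the product of those dilogarithms in $g_0^m$ that lie on this ray. In particular it is integral. Hence the lowest error in \eqref{Initial} can always be corrected by further dilogarithms. It follows that $g_\s$ and its factors are integral, which completes the proof of (1).
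\end{proof}

\subsection{Central quotients}

Let $K\subset N_\uf$ be a saturated sublattice with $\{K,N\}=0$. Put $\ol N=N/K$, and let $\ol P$ be the image of $P$. Let $\cI_K\subset\cO_q(\cX)$ be the ideal generated by the $z^\kappa-1$ with $\kappa\in K$. Let $\cU_K(\s)\subset\bbk_q[\ol N]$ be the algebra of elements that are regular at every unfrozen vector of $\s$. It is not automatic that such elements lift to $\cO_q(\cX)$, and we give a sufficient condition.

\begin{defn}
A seed is \emph{$K$-convex} if $P\cap K=0$. It is \emph{$K$-coprime} if its unfrozen vectors are pairwise linearly independent in $\ol N$.
\end{defn}

\begin{lem}
\label{UpperBound}
Suppose that $\s$ and $\mu_k(\s)$ are $K$-convex and that $\s$ is $K$-coprime. Then $\mu_k(\s)$ is $K$-coprime, and mutation identifies $\cU_K(\s)$ with $\cU_K(\mu_k(\s))$. In particular $\cU_0(\s)=\cO_q(\cX)$.
\end{lem}

\begin{proof}
By convexity, proportional vectors of $\mu_k(\s)$ must be positive multiples of each other. The map $\phi_k$ is a positively homogeneous bijection of $\ol N$ that fixes the line of $\bfe_k$. So such a pair would come from a proportional pair in $\s$.

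For the second claim it suffices to treat two unfrozen vectors $\bfe_j,\bfe_k$ at a time. As they are independent, we can adjoin to $\ol N$ two generators dual to $d_j\{\bfe_j,\cdot\}$ and $d_k\{\bfe_k,\cdot\}$. This gives a compatible pair, for which the claim is the invariance of quantum upper bounds \cite[Theorem 5.1]{BZ05}. Mutations preserve the cosets of $\ol N$, so the claim descends to $\bbk_q[\ol N]$.
\end{proof}

Let $\s$ be $K$-convex, so that $\ol P$ defines a partial order on $\ol N$ with finite intervals. For $g\in\bbk_q[\ol N]$ and $m\in\ol N$, choose a lift $f\in\bbk_q[N]$ and put $\ol c_m(g):=\sum_{n\mapsto m}c_n(f)$. By Theorem \ref{Theta}(1), the sum is finite and independent of the lift. The set
\[
\Sigma(g):=\{m\in\ol N:\ol c_m(g)\ne0\}
\]
lies in $\supp g+\ol P$ and has the same minimal elements as $\supp g$. If $g$ is regular at $\bfe_k$, we can lift it line by line to an element that is regular at $\bfe_k$. So if $\mu_k(\s)$ is also $K$-convex, Theorem \ref{Theta}(2) gives
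\begin{equation}
\label{SigmaMutation}
\Sigma(g')=\phi_k(\Sigma(g)).
\end{equation}

\begin{prop}
\label{Quotient}
Suppose that $\s$ is $K$-coprime and has a reddening sequence all of whose seeds are $K$-convex. Then $\cO_q(\cX)/\cI_K\to\cU_K(\s)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $g\in\cU_K(\s)$. By Lemma \ref{UpperBound}, it remains a Laurent polynomial along the sequence. Let $g''$ be its final expression, and let $\phi$ be the composite piecewise linear map. If $m\in\Sigma(g)$, then $\phi(m)\in\supp g''-\ol P$ by \eqref{SigmaMutation}, and $\phi(m)\in m+\ol P$ by \eqref{Green}. So $\Sigma(g)$ is bounded above and below, and hence finite. It follows that $g$ is a finite combination of the images of the $\vartheta_n$.

For $K=0$, this shows that the $\vartheta_n$ form a basis of $\cO_q(\cX)$. Since $z^\kappa\vartheta_n=\vartheta_{n+\kappa}$, the quotient by $\cI_K$ has a basis indexed by $\ol N$. Its image is dual to the functionals $\ol c_m$, so the map is injective.
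\end{proof}

\section{Moduli spaces of $G$-local systems}
\label{sec:moduli}

From now on $G$ is not of type $A$. Let $(a_{ij})$ be the Cartan matrix, with $a_{ij}=d_i(\alpha_i,\alpha_j)$, and let $Q_+=\sum\N\alpha_i$. The Coxeter number $h$ is even and at least $4$. The $(h/2)$-th power of a bipartite Coxeter element gives a reduced word $\bfi$ for $w_0$. Every letter occurs $h/2\ge2$ times in $\bfi$, and any two distinct letters alternate.

\subsection{Triangulations}
\label{sec:tri}

We recall the cluster structure of \cite{GS19}. The seed of a triangle depends on the choice of an apex and of a reduced word for $w_0$, which we write along the base. For each node $i$ draw a segment parallel to the base, called \emph{row $i$}. The letters equal to $i$ cut it into intervals. These intervals are vertices of the seed with multiplier $d_i$, and the two outer ones lie on the sides through the apex. Each remaining vertex lies on the base and is attached to one letter. Row $i$ seen from one end of an edge continues as row $i^*$ seen from the other end.

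The seed of an ideal triangulation is the amalgamation of the seeds of its triangles. For triangulations without self-folded triangles, a change of apex or word is a sequence of mutations in the interior of the triangle. A flip is a sequence of mutations in the interior of the quadrilateral.

Fix a vertex of a triangulated polygon, and take it as the apex of all its triangles. The sum of the basis vectors in their rows $i$ is a vector that does not depend on the triangulation of the polygon. Adding these vectors over all corners at a puncture $p$ gives a vector $\kappa_p(\alpha_i)$ in the kernel of the form. We extend $\kappa_p$ linearly to $Q$, so that $\mu_p^\beta=z^{\kappa_p(\beta)}$.

We also need self-folded triangles, for which we always take the enclosed puncture as apex.

\begin{lem}
\label{SelfFolded}
The amalgamated seed of every ideal triangulation lies in the mutation class of $\sP_{G,\bbS}$. Every flip is a sequence of mutations in the interior of its quadrilateral.
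\end{lem}

\begin{proof}
Flipping the loop of a self-folded triangle lowers the number of such triangles. So it suffices to consider a flip that creates one. Two sides of the quadrilateral that meet at a vertex $p$ are then glued together. Let $\bfe_a,\bfe_b$ be their vertices in row $i$. We have to show that the composite piecewise linear map $\phi$ sends $\bfe_a+\bfe_b$ to $\phi(\bfe_a)+\phi(\bfe_b)$.

In coordinates, $\phi$ is the min-tropicalization of the cluster transformation for configurations of four decorated flags of the Langlands dual group. Each new interior cluster variable is a Laurent polynomial in the old ones, and a polynomial in the frozen variables $A_a,A_b$ \cite[Proposition 11.2]{FZ03}. We must show that it has a term containing neither $A_a$ nor $A_b$. The locus $Z=\{A_a=A_b=0\}$ is irreducible, since it requires each of two flags to lie on a Schubert divisor of the flag at $p$. It is therefore enough to show that no other variable of either seed vanishes identically on $Z$.

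Take $p$ as the apex of every triangle that contains it. Up to monomials in the variables on the base, the row variables of such a triangle are Pl\"ucker coordinates $\Delta_\gamma$ of the flag at $p$, taken with respect to the two flags on the base. Here $\gamma$ lies in the orbit $W\omega_j$ of a fundamental weight, and $\Delta_\gamma$ is nonzero at the torus fixed flag labeled by $v\in W$ if and only if $v\omega_j=\gamma$. In the new triangle, $Z$ is given by $\Delta_{\omega_i}=\Delta_{w_0\omega_i}=0$.

We claim that for every other $\gamma$ there is a $v$ with $v\omega_j=\gamma$ and $v\omega_i\notin\{\omega_i,w_0\omega_i\}$. This is clear if $j=i$. If $j\ne i$ and both $v$ and $vs_i$ fail, then $\omega_i+\omega_{i^*}=\pm v\alpha_i$. Outside type $A$, the only root of the form $\omega_i+\omega_{i^*}$ is the long root $2\omega_1$ of $C_n$, and there $\alpha_1$ is short. This proves the claim.

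So the variables of the new triangle at $p$ do not vanish on $Z$. The claim also shows that $Z$ dominates the configurations of the other three flags, which takes care of the other new triangle. Each old triangle involves only one of the two equations, and the same argument applies to it.
\end{proof}

\subsection{Stars and the Weyl group action}
\label{sec:star}

Suppose that no edge has both ends at the puncture $p$. The triangles at $p$, with apex $p$ and word $\bfi$, form the \emph{star} of $p$. Its rows are circles. Number the letters in row $i$ by $k\in\Z/\nu$, and let $\bff_k$ be the basis vector of the interval between $k$ and $k+1$. Put
\[
u_k(m):=m(\bff_{k-1})+m(\bff_k)+\sum_{j\ne i}a_{ij}\,m(\bff_{j;k})-m(\bfx_k).
\]
Here $\bff_{j;k}$ is the interval of row $j$ that passes the letter $k$, and $\bfx_k$ is the vertex attached to $k$. The last term is omitted if there is no such vertex. With the appropriate direction of numbering, the exchange matrix of the star is given by
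\begin{equation}
\label{StarForm}
d_i\{\bff_k,\cdot\}=u_k-u_{k+1}.
\end{equation}

Mutate successively at $\bff_1,\dots,\bff_{\nu-1}$. We call this the \emph{row sequence}. By \eqref{StarForm}, the vector $\bff_k$ is unchanged before its turn, and the $k$-th step replaces the value of $u_{k+1}$ by $\max(u_k,u_{k+1})$. So the composite piecewise linear map $\phi$ satisfies
\begin{equation}
\label{Max}
u_\nu(\phi(m))=\max_ku_k(m).
\end{equation}
The final seed contains $-\bff_{\nu-1}$ and $\kappa_p(\alpha_i)-\bff_{\nu-1}$. The functional $u_\nu$ takes the values $-1$ and $1$ on these, and it vanishes on all other basis vectors. Their transposition is therefore the seed automorphism
\begin{equation}
\label{Reflection}
m\longmapsto m-u_\nu(m)\kappa_p(\alpha_i).
\end{equation}

\begin{thm}[\cite{GS19}; see also \cite{GS18}, \cite{IIO21}]
\label{GSThm}
\leavevmode
\begin{enumerate}
\item The simple reflection $s_i\in W_p$ acts by the transposition \eqref{Reflection} in the chart at the end of the row sequence. It fixes the monodromies at the other punctures.
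\item Let $\bbS$ be an annulus with two special points, or a connected surface of genus $g$ with $n\ge2$ marked points and $g+n\ge3$. Compose the elements $w_0\in W_p$ for all punctures, the involution $*$, and the rotation of each boundary component by one special point. The result is the cluster Donaldson--Thomas transformation. That is, it takes each seed to the endpoint of a reddening sequence.
\end{enumerate}
\end{thm}

The involution $*$ takes a seed of a triangulation to a seed of the same triangulation, and $\kappa_p(\beta)$ to $\kappa_p(\beta^*)$. If the star is a single self-folded triangle, the coordinate formula in (1) follows from the one for its double cover branched at $p$, by restricting to the points fixed by the deck transformation.

\subsection{Collars}
\label{sec:collar}

A \emph{collar} of $c$ is an annulus with core $c$, formed by triangles of a triangulation, whose interior edges all cross $c$. A triangle is \emph{upper} or \emph{lower} according to the side of the annulus that contains its base. We give all these triangles the word $\bfi$, and we label the rows of the collar as in the upper triangles. Vertices that do not lie in these rows are called \emph{outer}.

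Gluing the upper triangles into a star of $p_+$ and the lower ones into a star of $p_-$ gives a triangulation of $\bbS'$. We denote the seeds of $\bbS$ and $\bbS'$ by $\s$ and $\s'$, and their lattices by $N$ and $N'$. A superscript $\pm$ refers to the star of $p_\pm$, with its rows labeled as in the collar. Thus $\kappa^+(\beta)=\kappa_{p_+}(\beta)$ and $\kappa^-(\beta)=\kappa_{p_-}(\beta^*)$, and $\cI_c=\cI_K$ for
\[
K:=\{\kappa^+(\beta)-\kappa^-(\beta):\beta\in Q\}\subset N'.
\]

Call an arc of $\bbS'$ from $p_\pm$ to a marked point of $\bbS$ a \emph{radius}. If $c$ is admissible, we can choose disjoint radii at $p_+$ and $p_-$ and enclose them in self-folded triangles. Completing these to a triangulation gives a collar with two triangles, which is determined up to powers of the Dehn twist.

Every cyclic shuffle of the upper and lower words gives a seed of $\bbS$, as for double Bruhat cells \cite{FG06b}, \cite{GS19}. Its non-outer vertices are the \emph{chambers}, the intervals into which all the letters cut the rows. Exchanging adjacent upper and lower letters in different rows does not change the seed. Suppose that an upper letter $k$ is immediately followed by a lower letter $l$ in the same row $i$. With a suitable choice of left and right, the chamber $\bfv$ between them satisfies
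\begin{equation}
\label{CollarForm}
d_i\{\bfv,m\}=m(\bfv_{\rm left})+m(\bfv_{\rm right})+\sum_{j\ne i}a_{ij}\,m(\bfv_j)-m(\bfx_k)-m(\bfx_l).
\end{equation}
Here $\bfv_{\rm left}$ and $\bfv_{\rm right}$ are its neighbors in row $i$, and $\bfv_j$ is the chamber of row $j$ that passes it. Mutation at $\bfv$ exchanges the two letters. Moving a whole upper triangle past a lower one in this way is the flip of their common edge.

We now put this in a form suited to the Dehn twist. In the universal cover of the collar, assign to the letters of each row vectors $\pi\in N$, so that every chamber is the vector of its right end minus the vector of its left end. By \eqref{CollarForm}, mutation at $\bfv$ negates $\bfv$, adds it to its two neighbors and fixes all other basis vectors. So the same vectors $\pi$ and the same outer vectors describe the seeds of all shuffles.

Number the upper letters of row $i$ from left to right and the lower ones from right to left. Put
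\[
\bfv_{kl}:=\pi^-_l-\pi^+_k,\qquad \delta(\alpha_i):=\text{the sum of the chambers in row $i$},
\]
and extend $\delta$ linearly to $Q$. Define $\deg:N\to Q$ by giving degree $\alpha_i$ to each $\bfv_{kl}$ in row $i$, and degree $0$ to the outer vertices. Thus a chamber has degree $\alpha_i$ if it runs from an upper letter to a lower one, $-\alpha_i$ in the opposite case, and $0$ otherwise. Finally, define $\jmath:N'\to N$ to be the identity on outer vertices, and
\[
\jmath(\bff_k^+):=\bfv_{kl}-\bfv_{k+1,l},\qquad \jmath(\bff_l^-):=\bfv_{kl}-\bfv_{k,l+1}.
\]
In other words, an interval of a star goes to the sum of the chambers it contains.

\begin{prop}
\label{Lattice}
\leavevmode
\begin{enumerate}
\item For $m\in N'$ we have $d_i\{\bfv_{kl},\jmath(m)\}=u_k^+(m)+u_l^-(m)$. In particular $\{\bfx,\bfv_{kl}\}\ge0$ for every outer vertex $\bfx$.
\item The map $\jmath$ preserves the forms and identifies $\ol N:=N'/K$ with the kernel of $\deg$. We have $\jmath\kappa^\pm=\delta$ and $\{n,\delta(\beta)\}=(\deg n,\beta)$.
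\item The Dehn twist along $c$, in one of its two directions, acts by
\[
\tau=\Ad_\Pi\circ\,\tau_0,\qquad \tau_0(z^n)=z^{n+\delta(\deg n)},
\]
where $\Pi$ is a finite product of dilogarithms $\Psi_{q_i}(z^{\bfv_{kl}})$.
\end{enumerate}
\end{prop}

\begin{proof}
A chamber is the intersection of an upper interval $\bff^+$ and a lower interval $\bff^-$. The coordinate of $\jmath(m)$ on it is $m(\bff^+)+m(\bff^-)$. Substituting this in \eqref{CollarForm}, for a shuffle in which $k$ and $l$ are adjacent, gives (1).

Taking differences in (1) and comparing with \eqref{StarForm} shows that $\jmath$ preserves the pairing of a row vector with any vector. Pairings of two outer vertices are the same in both seeds. Take a shuffle in which the upper triangles are consecutive. Then each row has just two chambers of nonzero degree, and all its other chambers are intervals of the stars. The kernel and image of $\jmath$ can be read off from this. The last formula in (2) holds for $n=\bfv_{kl}$ by (1), and for $n$ of degree zero because $\kappa^+(\beta)$ lies in the kernel of the form.

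The Dehn twist moves the upper word once around the collar. This is a sequence of mutations at vectors $\bfv_{kl}$. The isomorphism from the initial seed to the final one replaces each $\pi_k^+$ in row $i$ by $\pi_k^+-\delta(\alpha_i)$, which gives $\tau_0$.
\end{proof}

\section{Cutting along a closed curve}
\label{sec:cut}

Let $c$ be admissible. Put $\bbL:=\cO_q(\sP_{G,\bbS})$ and $\bbL':=\cO_q(\sP_{G,\bbS'})$. Let $\bbL_\loc\supset\bbL$ be the algebra obtained by freezing all outer vertices of $\s$. The twist $\tau$ acts on it. We identify $\bbk_q[\ol N]$ with the part of $\bbk_q[N]$ of degree zero, and we write $f_\beta$ for the part of $f$ of degree $\beta$.

\subsection{The cutting map}

\begin{lem}
\label{Eta}
A $\tau$-invariant Laurent polynomial has all its degrees in $Q_+$. The map
\[
\eta:\bbL_\loc^\tau\longrightarrow\bbk_q[\ol N],\qquad f\longmapsto f_0,
\]
is an injective algebra homomorphism, and it does not depend on the shuffle.
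\end{lem}

\begin{proof}
Order $Q$ by $Q_+$. The series $\Pi$ is $1$ plus terms of positive degree. So if $\beta$ is a minimal degree of a nonzero invariant $f$, then $\tau_0f_\beta=f_\beta$. The map $\tau_0$ translates the finite set $\supp f_\beta$ by $\delta(\beta)$, so $\beta=0$. This proves the first two claims. A change of shuffle is a conjugation by $1$ plus terms of positive degree, which does not affect $f_0$.
\end{proof}

Until Section \ref{sec:indep}, we use a collar with two triangles, so that $\nu=h/2$ in both stars. Let $\sigma_i$ be the row sequence for row $i$, performed in both stars. By Theorem \ref{GSThm}(1) and Proposition \ref{Lattice}(1), the $i$-th generator of $W(c)$ acts in the resulting chart by the reflection
\[
r_i(m)=m-d_i\{\bfv_{\nu\nu},m\}\,\delta(\alpha_i),\qquad m\in\ol N.
\]

\begin{defn}
Let $\cB$ be the algebra of those $g\in\bbk_q[\ol N]$ which, for every $i$, remain Laurent polynomials along $\sigma_i$ and are invariant under $r_i$ at its end.
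\end{defn}

We first show that $\eta(\bbL_\loc^\tau)=\cB$.

\subsection{Reduction to rank one}

\begin{lem}
\label{Kronecker}
Let $\bfv,\bfw$ have multiplier $d_i$ and satisfy $d_i\{\bfv,\bfw\}=2$. Let $F$ be a Laurent polynomial whose exponents are of the form $a\bfv+b\bfw$ with $a,b\in\frac12\Z$ and $a\ge b$. If $F$ is regular at $\bfv$ and $\bfw$, then it is a polynomial in
\[
L:=z^{-(\bfv+\bfw)/2}+z^{(\bfv-\bfw)/2}+z^{(\bfv+\bfw)/2}.
\]
\end{lem}

\begin{proof}
One checks from \eqref{Transition} that $L$ satisfies the hypotheses. Let $F\ne0$. Let $b_0$ be the least value of $b$ on its support, and let $a_0$ be the greatest value of $a$.

If $b_0<0$, the part of $F$ on the line $b=b_0$ is divisible by $-2b_0$ binomials in $z^\bfv$. It begins at some $a\ge b_0$, so $a_0\ge-b_0$. Equality forces $b_0(\bfv+\bfw)\in\supp F$. In the same way, regularity at $\bfw$ shows that $a_0>0$ implies $b_0\le-a_0$.

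Since $a_0\ge b_0$, it follows that $b_0=-a_0\le0$ and $b_0(\bfv+\bfw)\in\supp F$. Subtract the multiple of $L^{-2b_0}$ that removes this term. By what we have just shown, the remainder is zero or has a larger $b_0$. The lemma follows by induction.
\end{proof}

\begin{prop}
\label{Into}
We have $\eta(\bbL_\loc^\tau)\subset\cB$.
\end{prop}

\begin{proof}
The vectors mutated in $\sigma_i$ are chambers of $\s$ of degree zero. So we can perform $\sigma_i$ on $\s$, and this respects the grading. In particular, $\eta(f)$ remains a Laurent polynomial along $\sigma_i$ for $f\in\bbL_\loc^\tau$.

The other two chambers in row $i$ are $\bfv:=\bfv_{\nu\nu}$ and $\delta(\alpha_i)-\bfv_{11}$. By Proposition \ref{Lattice}(1), the mutation at $\bff_k^+$ fixes $\bfv$ and takes $\delta(\alpha_i)-\bfv_{kl}$ to $\delta(\alpha_i)-\bfv_{k+1,l}$. The mutations at $\bff_l^-$ behave in the same way. So the final seed contains $\bfv$ and $\bfw:=\delta(\alpha_i)-\bfv$, and $d_i\{\bfv,\bfw\}=2$.

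In this seed, the part of $f$ with degrees in $\Z\alpha_i$ is regular at $\bfv$ and $\bfw$. Write it as $\sum_yz^yF_y$, where $y\in N\otimes\Q$ is orthogonal to $\bfv$ and $\bfw$, and $F_y$ has exponents $a\bfv+b\bfw$ with $a,b\in\frac12\Z$. Pairing with $\delta(\alpha_i)$ shows that the corresponding term has degree $(a-b)\alpha_i$. Hence $a\ge b$ by Lemma \ref{Eta}.

By Lemma \ref{Kronecker}, each $F_y$ is a polynomial in $L$. So $\eta(f)$ is a sum of terms $z^y$ times a polynomial in $z^{\delta(\alpha_i)/2}+z^{-\delta(\alpha_i)/2}$. The reflection $r_i$ fixes $y$ and negates $\delta(\alpha_i)$, so it fixes $\eta(f)$.
\end{proof}

\subsection{Lifting Weyl group invariants}

Consider the cone
\[
C:=\{m\in\ol N:u_k^+(m)+u_l^-(m)\le0\text{ whenever $k$ and $l$ lie in the same row}\}.
\]
In this subsection we freeze the outer vertices of both $\s$ and $\s'$. So $\ol P\subset\ol N$ is generated by the intervals of the two stars.

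\begin{lem}
\label{Cone}
\leavevmode
\begin{enumerate}
\item Every minimal exponent of an element of $\cB$ lies in $C$.
\item For $m\in C$, the theta function $\vartheta_m$ of $\s$ lies in $\bbL_\loc^\tau$. Moreover $\eta(\vartheta_m)$ is supported in $m+\ol P$, and its coefficient of $z^m$ is $1$.
\item The set $C\cap(n+\ol P)$ is finite for every $n\in\ol N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sequence $\sigma_i$ does not mutate the vertices on the two radii. A nonzero vector of $K$ has coordinates of both signs on these vertices, so all seeds along $\sigma_i$ are $K$-convex. Let $g\in\cB$. By \eqref{SigmaMutation} and \eqref{Max}, the set $\Sigma(g)$ is invariant under
\[
m\longmapsto m-\max_{k,l}\big(u_k^+(m)+u_l^-(m)\big)\,\delta(\alpha_i),
\]
where $k$ and $l$ run over row $i$. Since $\delta(\alpha_i)\in\ol P$, the maximum cannot be positive at a minimal element of $\Sigma(g)$.

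(2) The chambers form the unfrozen part of a seed for the annulus with two special points. It has a reddening sequence by Theorem \ref{GSThm}(2), so $\vartheta_m\in\bbL_\loc$. By Proposition \ref{Lattice}(1), we have $\{\bfv_{kl},m\}\le0$ for all $k,l$. So the piecewise linear maps between shuffles all fix $m$, and $\vartheta_m$ is the theta function labeled by $m$ in every shuffle. Since $\tau_0$ also fixes $m$, we get $\tau\vartheta_m=\vartheta_m$.

Let $m+\jmath(n)$ be an exponent of $\eta(\vartheta_m)$, where $n$ is a combination of intervals of the stars. Then $\jmath(n)$ has non-negative coordinates in every shuffle. Any upper and lower intervals of one row meet in a chamber of some shuffle. Hence $\min_kn(\bff_k^+)+\min_ln(\bff_l^-)\ge0$ in each row. After adding an element of $K$, all coordinates of $n$ are non-negative.

(3) Consider a point of $C$ obtained by adding to $n$ a non-negative combination of intervals. Let $M_j$ be the sum of its coefficients in row $j$ of both stars. Add the inequalities defining $C$ in row $i$ for $k=l=1,\dots,\nu$. Each interval of another row passes exactly one letter of row $i$, so this bounds $\sum_ja_{ij}M_j$ from above in terms of $n$. The inverse of the Cartan matrix has positive entries, so the $M_j$ are bounded.
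\end{proof}

\begin{prop}
\label{Local}
The map $\eta:\bbL_\loc^\tau\to\cB$ is an isomorphism.
\end{prop}

\begin{proof}
Let $g\in\cB$, and let $m$ be a minimal exponent of $g$. By Lemma \ref{Cone}(1) and (2), we can remove this term by subtracting a multiple of $\eta(\vartheta_m)$. This introduces only larger exponents, and the result lies in $\cB$ by Proposition \ref{Into}. When we repeat the step, all the exponents removed lie in the finite set $C\cap(\supp g+\ol P)$. So the process ends with zero.
\end{proof}

\subsection{Outer vertices}

\begin{lem}
\label{Outer}
Let $\bfx$ be an unfrozen outer vertex of $\s$, and let $f\in\bbL_\loc^\tau$. Then $f$ is regular at $\bfx$ if and only if $\eta(f)$ is.
\end{lem}

\begin{proof}
The vector $\bfx$ has degree zero, so mutation at $\bfx$ acts on each $f_\beta$ separately. This gives one direction.

Conversely, suppose that $f_0'$ is a Laurent polynomial. By Proposition \ref{Lattice}(1), each $z^{\bfv_{kl}}$ is regular at $\bfx$. So after the mutation, $\Pi$ becomes a series $\Pi'$ equal to $1$ plus terms of positive degree, with a Laurent polynomial over $\Q(q^{1/d})$ in each degree. Since $\tau_0$ fixes $z^\bfx$, we have $f'=\Ad_{\Pi'}\tau_0f'$.

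Let $\beta\ne0$, and assume that the parts of $f'$ of lower degree are Laurent polynomials. Then so is $f_\beta'-\tau_0f_\beta'$. The element $f_\beta'$ is given by a rational function of $z^\bfx$ on each of finitely many lines $n+\Z\bfx$. The finite set of lines on which it is not a Laurent polynomial is thus invariant under translation by $\delta(\beta)$. As $\delta(\beta)$ is not proportional to $\bfx$, this set is empty. The lemma follows by induction on $\beta$.
\end{proof}

\subsection{The central quotient of the cut surface}

We use the following topological fact. Consider the triangulations of $\bbS'$ in which each of $p_\pm$ lies on exactly one edge, and this edge is a radius. Any two of them are connected by moves of two kinds:
\begin{enumerate}
\item[(a)] flip an edge that does not belong to the two self-folded triangles at $p_\pm$;
\item[(b)] flip the loop of one of these triangles, which creates a second radius, and then flip the old radius.
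\end{enumerate}
This is the transitivity of flips \cite{FST12} for the orbifold in which $p_\pm$ are the orbifold points.

\begin{prop}
\label{CutQuotient}
The map $\bbL'/\cI_c\to\cU_K(\s')$ is an isomorphism.
\end{prop}

\begin{proof}
A nonzero vector of $K$ has at least four nonzero coordinates in $\s'$, so $\s'$ is $K$-coprime. Let $\fS$ be the set of seeds that can be reached from $\s'$ through $K$-convex seeds. By Proposition \ref{Quotient}, it suffices to show that each factor of the Donaldson--Thomas transformation in Theorem \ref{GSThm}(2) preserves $\fS$. An automorphism that preserves $K$ and maps one seed of $\fS$ into $\fS$ preserves all of $\fS$.

Suppose that a triangulation contains radii $e_+$ and $e_-$ at $p_+$ and $p_-$. The coordinates of $\kappa^+(\beta)-\kappa^-(\beta)$ on $e_\pm$ are those of $\pm\beta$, and mutations at other vertices do not change them. So every seed obtained by such mutations is $K$-convex. Triangulations containing $e_\pm$ are connected by flips of the other edges, and the moves (a) and (b) connect all choices of $e_\pm$. Hence $\fS$ contains the seeds of all triangulations with a radius at each of $p_\pm$. It follows that $*$ and the rotation preserve $\fS$.

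The $i$-th generator of $W(c)$ fixes the seed at the end of $\sigma_i$, which lies in $\fS$. So $(w_0,w_0)\in W(c)$ preserves $\fS$.

It remains to treat $s_i\in W_p$ for a puncture $p$ of $\bbS$. Fix $e_\pm$. If at most one of them ends at $p$, complete them to a triangulation in which $p$ lies on a single edge. Let $\bff_0$ be the vertex of row $i$ on that edge. Then the row sequence avoids $e_\pm$, so $s_i$ fixes a seed of $\fS$.

If both radii end at $p$, take a star of $p$ with two triangles, whose bases join $p_+$ to $p_-$. Let $\bff_0$ lie on $e_-$. Choose the Coxeter word so that its first letter $j$ is a neighbor of $i$ in the Dynkin diagram. Suppose that $0\neq m\in K$ has non-negative coordinates in some seed along the row sequence. Its coordinates on $e_-$ and in the rows other than $i$ have not changed, so they are non-negative in the seed of the triangulation. There, the only nonzero coordinate of $m$ on $e_+$ must be a negative number $b$ in row $i$. On the bases, the contributions of $p_+$ and $p_-$ cancel.

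Since $W_p$ fixes $m$, all the functionals $u_k$ of this star vanish on $m$, by \eqref{StarForm} and \eqref{Reflection}. Apply this to the first letter after $e_+$. It shows that $m$ has coordinate $-a_{ji}b<0$ on the next interval of row $j$, which is a contradiction. So the row sequence stays in $\fS$, and $s_i$ preserves $\fS$.
\end{proof}

\subsection{Independence of the collar}
\label{sec:indep}

\begin{prop}
\label{Independent}
For $f\in\bbL^\tau$, the Laurent polynomials $\eta(f)$ computed from different triangulations with a two-triangle collar are related by the transition maps of $\sP_{G,\bbS'}$.
\end{prop}

\begin{proof}
We allow collars with more triangles. Consider a flip in a quadrilateral that lies outside the collar, or that is formed by two adjacent upper triangles, or by two adjacent lower triangles. In the last two cases the collar loses one triangle. The same flip can be made on $\bbS'$.

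Take a shuffle in which the upper triangles are consecutive. Then $\jmath$ matches the basis vectors of $\s'$ with basis vectors of $\s$, except for those on one radius at each of $p_\pm$. In particular it matches the mutated vectors, which have degree zero. Since $\jmath$ preserves the forms, it intertwines the two transition maps, and it still matches the basis vectors afterwards.

The vectors $\kappa^\pm(\alpha_i)$ and $\delta(\alpha_i)$ are sums of rows at vertices of polygons, so the flip does not change them (Section \ref{sec:tri}). The remaining values of $\jmath$ are determined by $\jmath\kappa^\pm=\delta$, and the grading is determined by pairing with $\delta$. Hence $\jmath$ and $\deg$ are the same before and after the flip, and $\eta$ is compatible with it. This argument allows any words in the triangles produced by the flip, so it also covers changes of words.

Move (a) is a flip of this kind. In move (b) at $p_+$, say, the first flip produces a collar with two upper triangles. Moving the lower triangle past one of them is a change of shuffle, which does not affect $\eta$. The two upper triangles are then adjacent along the edge corresponding to the old radius, so the second flip is again of the kind considered. Finally, powers of the Dehn twist are changes of shuffle.
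\end{proof}

\subsection{Main results}

\begin{thm}
\label{MainThm}
Let $G$ be a split simple adjoint group not of type $A$, and let $c$ be an admissible curve on $\bbS$.
\begin{enumerate}
\item The map $\eta$ defines an isomorphism of $\bbk_q$-algebras
\[
\eta_c:\cO_q(\sP_{G,\bbS})^\tau\xrightarrow{\ \sim\ }\big(\cO_q(\sP_{G,\bbS'})/\cI_c\big)^{W(c)}.
\]
It is independent of all choices, and it is equivariant under the mapping classes that preserve $c$.
\item Let $R_G(c)$ be the preimage of the algebra $\bbk_q[Q]^W$ of invariant combinations of the $\mu_{p_+}^\beta$. Then $\cO_q(\sP_{G,\bbS})^\tau$ is the centralizer of $R_G(c)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Proposition \ref{CutQuotient} and the definition of $\cB$, we have
\[
(\bbL'/\cI_c)^{W(c)}=\cU_K(\s')\cap\cB.
\]
Let $f\in\bbL^\tau$. Then $\eta(f)\in\cB$ by Proposition \ref{Into}, and $\eta(f)$ is regular at the unfrozen outer vertices by Lemma \ref{Outer}. Since $\nu\ge2$, each interval of a star is a chamber of degree zero in some shuffle: put all letters of the other word into a different interval of that row. Hence $\eta(f)$ is regular at these intervals too, and so it lies in $\cU_K(\s')\cap\cB$.

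Conversely, let $g\in\cU_K(\s')\cap\cB$. By Proposition \ref{Local}, we have $g=\eta(f)$ for a unique $f\in\bbL_\loc^\tau$. It is regular at the chambers, and at the unfrozen outer vertices by Lemma \ref{Outer}. So $f\in\bbL$ by Lemma \ref{UpperBound}.

Independence of the choices is Proposition \ref{Independent}. A mapping class that preserves $c$ carries the construction for one triangulation to the construction for another, which gives equivariance. This includes classes that exchange the two sides of $c$, since the construction is symmetric under a half turn of the collar.

(2) The algebra $\eta_c(R_G(c))$ is central, so $\bbL^\tau$ commutes with $R_G(c)$. Conversely, let $f\neq0$ commute with $R_G(c)$, and let $\beta$ be a minimal degree of $f$. Let $\chi\in R_G(c)$ correspond to the sum over all roots $\gamma$ of $z^{\delta(\gamma)}$. By Lemma \ref{Eta} and Proposition \ref{Lattice}(2), the part of $[\chi,f]$ of degree $\beta$ is
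\[
f_\beta\sum_\gamma\big(q^{2(\beta,\gamma)}-1\big)z^{\delta(\gamma)}.
\]
This vanishes only if $\beta=0$. So an element of the centralizer has its degrees in $Q_+$, and it is determined by its part of degree zero. The element $\tau f$ lies in the centralizer and has the same part of degree zero as $f$. Hence $\tau f=f$.
\end{proof}

\section{Quantum traces and tensor products}
\label{sec:app}

We keep the assumptions of Theorem \ref{MainThm}. Fock and Goncharov also conjectured that traces of monodromies have canonical quantizations \cite{FG09}. For a representation $V$ of $G$, let $\chi_V^q(c)\in R_G(c)$ be the preimage under $\eta_c$ of the character of $V$. An orientation of $c$ determines which puncture is $p_+$.

\begin{cor}
The elements $\chi_V^q(c)$ are Laurent polynomials in every cluster chart, and the mapping class group permutes them as it permutes oriented admissible curves. They satisfy
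\[
\chi^q_V(c)\chi^q_{V'}(c)=\chi^q_{V\otimes V'}(c),
\]
and those attached to disjoint curves commute. At $q=1$, the element $\chi_V^q(c)$ is the trace in $V$ of the monodromy along $c$.
\end{cor}

\begin{proof}
The first statements follow from Theorem \ref{MainThm}(1). If $c'$ is disjoint from $c$, then the twist along $c$ fixes $\chi_V^q(c')$, so this element commutes with $R_G(c)$.

The classical monodromy along $c$ is a product of torus elements for the chambers and elementary unipotent elements for the letters \cite{FG06b}. Its trace is a $\tau$-invariant Laurent polynomial. The terms of degree zero come from the torus elements alone, and they give the character of $V$. The proof of Lemma \ref{Eta} is valid at $q=1$, so the trace equals the specialization of $\chi_V^q(c)$.
\end{proof}

Let $\odot_n$ be the disk with $n\ge2$ punctures and two special points, and let $\odot$ be the disk with one puncture and two special points. The potentials and Cartan monomials at the special points define homomorphisms $\iota_n$ and $\iota$ from $\fD_q(\fg)$ to the algebras of these surfaces. Under amalgamation, $\iota_n$ is the iterated coproduct \cite{GS19}, \cite[Section 4.3]{IY23}. Let $c$ surround all the punctures of $\odot_n$. The cut surface is the union of $\odot$ and a sphere $S_{0,n+1}$ with $n+1$ punctures.

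\begin{cor}
There is an isomorphism
\[
\cO_q(\sP_{G,\odot_n})^{R_G(c)}\simeq\Big(\cO_q(\sP_{G,\odot})\otimes_{\bbk_q[Q]}\cO_q(\sP_{G,S_{0,n+1}})\Big)^W.
\]
It takes $\iota_n(x)$ to $\iota(x)\otimes1$ for each Chevalley generator $x$. The braid group on $n$ strands acts through the second factor.
\end{cor}

\begin{proof}
The potentials and Cartan monomials are invariant under mapping classes, so they lie in the centralizer. For a given special point, choose a collar based at the other special point. The functions at the given point then involve only outer vertices, and they have the same expressions on $\odot_n$ and on $\odot$. Now apply Theorem \ref{MainThm}.
\end{proof}

This is the algebraic counterpart of decomposing a tensor product of positive representations. The first factor acts on the summands, and the second acts on the multiplicity spaces.

Two questions are not addressed here. In type $A$, Schrader and Shapiro \cite{SS25} go beyond the centralizer and recover the whole algebra $\cO_q(\sP_{G,\bbS})$ from the cut surface, using twist coordinates and residue conditions. The parts of nonzero degree in Section \ref{sec:collar} provide twist coordinates in every type, and we expect the residue conditions to reduce to rank one as well. Secondly, Lemma \ref{Cone} compares only leading terms. It would be interesting to know whether $\eta_c$ takes each $\tau$-invariant theta function to the sum of a single $W(c)$-orbit of theta functions.

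\end{document}
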